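# ON THE SPACE OF PAIRS OF CUBES AND THE 5-TORSION IN CLASS GROUPS OF QUADRATIC FIELDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. To an ideal class of order five in a quadratic field we attach a pair of $2\times2\times2$ cubes which is a pure spinor in dimension ten. By counting these pairs we prove that the 5-torsion subgroups of the class groups of quadratic fields with $|D|\le X$ have total size $O(X^{1+\epsilon})$. The exponent is best possible. The weak form of Malle's conjecture for the dihedral group of order ten over $\mathbb Q$ follows.

## Introduction

In what follows $D$ is the discriminant of a quadratic field, and $h_\ell(D)$ is the number of its ideal classes killed by $\ell$. A main reason for studying zeta functions of prehomogeneous vector spaces is to obtain density theorems for class groups and number fields. The model is the space of binary cubic forms, which gives the mean value of $h_3(D)$ [6]. Wright and Yukie [17] found the arithmetic meaning of several larger spaces, and Yukie [18] determined the poles of the zeta function for the most non-split form of the space of cubes. No such space is known to give the mean value of $h_5(D)$. Cohen and Lenstra [5] predict that this mean is $2$ for $D<0$ and $6/5$ for $D>0$ (see the survey [8]), but even the exponent of the first moment has been open.

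We determine this exponent. Theorem (4.1) states that

$$\sum_{|D|\le X}h_5(D)\ll_\epsilon X^{1+\epsilon}.$$

Heath-Brown and Pierce [11] obtained the exponent $5/4$ for $D<0$. Bounds for both signs were given by Frei and Widmer [10] and by Koymans and Thorner [13], who reached $4/3$; see also [3], [9]. We know of no earlier exponent below $5/4$. As a consequence, the number of dihedral quintic fields of discriminant at most $X$ is $X^{1/2+o(1)}$, which is the exponent predicted by Malle [16]. We do not obtain the Cohen–Lenstra constants.

In §1, we attach to a class of order five a pair of cubes of the kind studied by Bhargava [1], and observe that the pair is a pure spinor. It therefore determines an isotropic lattice of rank five, whose shortest vector $w$ has length $O(X^{1/10})$. There are about $X^{4/5}$ such vectors, and the spinors belonging to one $w$ lie on a quadric surface with about $X^{1/5}$ relevant points. The underlying variety is a linear section of the spinor tenfold. The geometry of such sections is studied in [14], and one with $\mathrm{SL}(2)\times\mathrm{SL}(2)$ symmetry appears in [15]. We use only the classical theory of spinors [4].

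In §2, we bound the number of points on a quadric surface uniformly. The method of slicing into conics is that of Browning and Heath-Brown [2], but we need arbitrary norms and discriminants. In §3, we treat the cusp by an elementary count of the type used in [11], and we sum over $w$ by a variant of Linnik's basic lemma (see [7]). The theorem is proved in §4.

If $V$ is a space of tensors or matrices, $V_{\mathbb Z}$ is the set of its elements with integer entries, and $|\ |$ is the standard Euclidean norm. The covolume of a Euclidean lattice $\Lambda$ in its span is $\operatorname{cov}(\Lambda)$. For an integer $n\ne0$, $s(n)$ is the largest integer whose square divides $n$. The letter $\epsilon$ stands for an arbitrarily small positive number, which may change from line to line. Implied constants depend at most on $\epsilon$.

## §1 The space of pairs of cubes

Let $E$ be the space of column vectors of size two, with standard basis $f_1,f_2$ and form $\langle u,v\rangle=u_1v_2-u_2v_1$. We extend $\langle\ ,\ \rangle$ to $E^{\otimes3}$ factor by factor, and put $e_{ijk}=f_i\otimes f_j\otimes f_k$. For a $2\times2$ matrix $M$, let $M_{(i)}$ be its action on the $i$-th factor and $\overline M$ its adjugate. Thus $\langle Mu,v\rangle=\langle u,\overline Mv\rangle$.

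The group $G=\mathrm{SL}(2)\times\mathrm{SL}(2)$ acts on $V=E^{\otimes3}\oplus E^{\otimes3}$ by

$$(g_1,g_2)(x_1,x_2)=\big((g_1\otimes g_2\otimes g_1)x_1,\ (g_1\otimes g_2\otimes g_2)x_2\big).$$

It preserves the symplectic form $[x,y]=\langle x_1,y_1\rangle-\langle x_2,y_2\rangle$. Let $K\subset V$ be the four dimensional invariant subspace of the elements

$$\kappa(u,v)=(f_1\otimes v\otimes f_2-f_2\otimes v\otimes f_1,\ \ u\otimes f_1\otimes f_2-u\otimes f_2\otimes f_1).$$

Its orthogonal complement $V^0$ consists of the pairs with $x_1$ symmetric in the factors $1,3$ and $x_2$ symmetric in the factors $2,3$.

Let $W$ be the ten dimensional space of triples $w=(A,B,M)$ of $2\times2$ matrices with $\operatorname{tr}A=\operatorname{tr}B=0$. We let $G$ act by $gw=(g_1Ag_1^{-1},g_2Bg_2^{-1},g_1Mg_2^{-1})$. The scalars

$$a=A^2,\qquad b=B^2,\qquad \mu=\det M,\qquad \tau=\operatorname{tr}(AMB\overline M)$$

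are invariants, and $Q(w)=a-b+\mu$ is a split quadratic form. We put $Q(w,w')=Q(w+w')-Q(w)-Q(w')$. Define operators on $V$ by

$$c_\pm(w)(x_1,x_2)=\big((A_{(1)}\pm B_{(2)})x_1+M_{(3)}x_2,\ \ (-A_{(1)}\pm B_{(2)})x_2+\overline M_{(3)}x_1\big).$$

The maps $c_\pm$ are $G$-equivariant. The parts coming from $A$ and $M$ anticommute, and both commute with the part coming from $B$. Using also $\overline A=-A$ and $\overline B=-B$, we get

$$c_\pm(w)c_\mp(w)=Q(w),\qquad [c_\pm(w)x,y]=-[x,c_\pm(w)y].\tag{1.1}$$

So $V\oplus V$ is a 32 dimensional graded module over the Clifford algebra of $Q$. It is therefore the spin module, its summands are the half-spin modules, and $[\ ,\ ]$ is the invariant pairing between them.

For $x\in V\setminus\{0\}$, the space $U(x)=\{w\in W\mid c_+(w)x=0\}$ is totally isotropic. We call $x$ *pure* if $\dim U(x)=5$. For $j=1,3,5$, let $\beta_j(x,y)\in\wedge^jW$ correspond under $Q(\ ,\ )$ to the alternating form

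$$(w_1,\dots,w_j)\mapsto\sum_{\pi\in\mathfrak S_j}\operatorname{sgn}(\pi)\,[c_+(w_{\pi(1)})c_-(w_{\pi(2)})\cdots c_+(w_{\pi(j)})x,\ y].$$

The bilinear maps $\beta_j$ are $G$-equivariant and have bounded denominators on $V_{\mathbb Z}$. By (1.1), $\beta_1$ is symmetric. The next proposition is classical; see Chapter III of [4].

**Proposition (1.2)** (1) *If $w\neq0$ is isotropic, then $\ker c_\pm(w)=\operatorname{im}c_\mp(w)$ has dimension eight. If $w,w'$ span a totally isotropic plane, then $\ker c_+(w)\cap\ker c_+(w')$ has dimension four.*

(2) *An element $x\neq0$ is pure if and only if $\beta_1(x,x)=0$. It is then determined by $U(x)$ up to a scalar.*

(3) *If $x,y$ are pure, then $j=\dim(U(x)\cap U(y))$ is odd, $\beta_i(x,y)=0$ for $i<j$, and $\beta_j(x,y)$ spans $\wedge^j(U(x)\cap U(y))$.*

We associate with $w$ the quaternary quadratic form

$$\phi_w(u,v)=[c_-(w)\kappa(u,v),\kappa(u,v)]=2\langle Au,u\rangle-2\langle Bv,v\rangle+2\langle u,Mv\rangle.$$

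The determinant of its Gram matrix is

$$\Delta(w)=\det\begin{pmatrix}2A&-M\\ \overline M&-2B\end{pmatrix}=16ab+\mu^2-4\tau.\tag{1.3}$$

Let $\mathscr W$ be the set of $w\in W_{\mathbb Z}$ such that $Q(w)=0$ and $\phi_w$ has rank at least three.

**Proposition (1.4)** *Let $w\in\mathscr W$ be primitive. Then $\Lambda_w=V^0_{\mathbb Z}\cap\ker c_+(w)$ has rank four, and $\beta_1(x,y)=F_w(x,y)w$ for a symmetric bilinear form $F_w$ on $\Lambda_w$. The form $2F_w$ is integer valued, has the same rank as $\phi_w$, and has determinant in $\Delta(w)\mathbb Q^{\times2}$.*

*Proof.* Let $L=\ker c_+(w)$. If $x\in L$ and $y=c_-(w)y'$, then (1.1) and its polarization give

$$[c_+(w')x,y]=-[c_-(w)c_+(w')x,y']=-Q(w',w)[x,y']$$

for all $w'\in W$. So $\beta_1(x,y)=F_w(x,y)w$ on $L$, where $F_w(x,y)=-[x,y']$. This form is non-degenerate on $L$. Since $Q(w',w)\in\{1,2\}$ for some $w'\in W_{\mathbb Z}$, the form $2F_w$ is integral on $L\cap V_{\mathbb Z}$.

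Choose a rational $w'$ which spans a totally isotropic plane with $w$. On $L\cap\ker c_+(w')$ the values of $\beta_1$ are multiples of both $w$ and $w'$, so they vanish. By Proposition (1.2)(1), $L$ is hyperbolic, and its determinant is a square.

Next we show that $c_-(w)$ is injective on $K$. Suppose it kills $\kappa(u,v)\ne0$. The computation above, with the signs exchanged, gives $\phi_{w'}(u,v)=\lambda Q(w',w)$ for all $w'$, with a constant $\lambda$. The left side does not vanish identically, so $\lambda\neq0$. Comparing coefficients, $A,B,\overline M$ are multiples of $u\langle u,\cdot\rangle$, $v\langle v,\cdot\rangle$, $v\langle u,\cdot\rangle$ respectively. Then $\phi_w$ depends on only two linear forms, which is a contradiction.

Thus $c_-(w)K$ is a four dimensional subspace of $L$, on which $F_w$ is $-\phi_w$. Its orthogonal complement in $L$ is $L\cap V^0$. A subspace and its orthogonal complement have the same radical. If the radical is zero, the product of their determinants is that of $L$ up to a square. Q.E.D.

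Put $x^0=(e_{121}-e_{212},\ e_{111}-e_{222})\in V^0$. Substitution shows that $c_+(w)x^0=0$ when

$$A=\begin{pmatrix}\lambda_0&\lambda_1\\ \lambda_2&-\lambda_0\end{pmatrix},\quad B=\begin{pmatrix}\lambda_0&\lambda_3\\ \lambda_4&-\lambda_0\end{pmatrix},\quad M=\begin{pmatrix}-\lambda_3&\lambda_2\\ \lambda_1&-\lambda_4\end{pmatrix}.$$

So $x^0$ is pure, and these triples form $U(x^0)$. For such $w$,

$$\begin{aligned}\tfrac12\phi_w={}&2\lambda_0(u_1u_2-v_1v_2)+\lambda_1(u_2^2+u_1v_1)-\lambda_2(u_1^2+u_2v_2)\\&-\lambda_3(v_2^2-u_2v_1)+\lambda_4(v_1^2-u_1v_2).\end{aligned}$$

Hence $\phi_w$ vanishes at the five vectors

$$(u_1,u_2,v_1,v_2)=(\zeta,-\zeta^{-1},-\zeta^2,\zeta^{-2}),\qquad \zeta^5=1,\tag{1.5}$$

and these span $\mathbb C^4$.

Now let $k=\mathbb Q(\sqrt D)\subset\mathbb C$, with conjugation $\sigma$, and let $\mathfrak c$ be an ideal class of order five. Choose an integral ideal $\mathfrak a\in\mathfrak c$ of norm $N$, and write $\mathfrak a^5=(\delta)$. Replacing $(\mathfrak a,\delta)$ by $(\mathfrak a^6,\delta^6)$ if needed, we may assume $\delta\delta^\sigma=N^5$. Let $\xi,\eta\in k^2$ be columns formed by $\mathbb Z$-bases of $\mathfrak a,\mathfrak a^2$, ordered so that $\langle\xi,\xi^\sigma\rangle=N\sqrt D$ and $\langle\eta,\eta^\sigma\rangle=N^2\sqrt D$. We attach to $(D,\mathfrak c)$ the point

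$$x=\frac1{\sqrt D}\left(\frac{\xi\otimes\eta^\sigma\otimes\xi-\xi^\sigma\otimes\eta\otimes\xi^\sigma}{N^2},\ \ \frac{\xi\otimes\eta\otimes\eta}{\delta}-\frac{\xi^\sigma\otimes\eta^\sigma\otimes\eta^\sigma}{\delta^\sigma}\right).$$

Each entry has the form $(\alpha-\alpha^\sigma)/\sqrt D$ with $\alpha\in\mathcal O_k$, so $x\in V_{\mathbb Z}$.

Let $\theta^5=\delta$ and $\rho^2=\sqrt D$, with $\theta,\rho$ real if $D>0$, and put $\theta_*=N/\theta$. Then

$$x=\rho\,\gamma x^0,\qquad \gamma_1=\rho^{-1}\Big(\frac{\xi}{\theta},\frac{\xi^\sigma}{\theta_*}\Big),\quad \gamma_2=\rho^{-1}\Big(\frac{\eta}{\theta^2},\frac{\eta^\sigma}{\theta_*^2}\Big),\tag{1.6}$$

and $\gamma=(\gamma_1,\gamma_2)\in G_{\mathbb C}$.

**Proposition (1.7)** (1) *The point $x$ is pure and lies in $V^0_{\mathbb Z}$. There is $g_x\in G_{\mathbb R}$ such that $g_x\gamma$ lies in a fixed finite set. In particular, $|g_xx|\ll|D|^{1/4}$.*

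(2) *The point $x$ is primitive, and its stabilizer in $G_{\mathbb C}$ has order five. Its $G_{\mathbb Z}$-orbit determines $D$ and $\{\mathfrak c,\mathfrak c^{-1}\}$.*

(3) *Every non-zero $w\in U(x)\cap W_{\mathbb Z}$ belongs to $\mathscr W$.*

*Proof.* (1) The first assertion follows from (1.6). If $D>0$, then $\gamma$ is real. If $D<0$, the two columns of $\rho\gamma_i$ are complex conjugate. So $\gamma_i$ is a scalar multiple of a real matrix times $\left(\begin{smallmatrix}1&1\\ \sqrt{-1}&-\sqrt{-1}\end{smallmatrix}\right)$, and we normalize the determinants.

(2) Contract the first factor of $x_1$ with a vector $n$, and take the determinant of the resulting matrix. This gives $\langle\xi,n\rangle\langle\xi^\sigma,n\rangle/N$, the norm form of $\mathfrak a$. It is primitive, and its class determines $D$ and $\mathfrak c^{\pm1}$.

For $x^0$, contracting the first or the second factor gives $\pm n_1n_2$. So the stabilizer of $x^0$ consists of diagonal elements $(\operatorname{diag}(z,z^{-1}),\operatorname{diag}(z',z'^{-1}))$. These must satisfy $z'=z^2$ and $zz'^2=1$.

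(3) By (1.5) and (1.6), $\phi_w$ vanishes at the five vectors

$$\big(\xi/\vartheta-\xi^\sigma\vartheta/N,\ \ -\eta/\vartheta^2+\eta^\sigma\vartheta^2/N^2\big),\qquad\vartheta^5=\delta,$$

which span $\mathbb C^4$. Suppose $\phi_w$ has rank at most two. Then it is a product of two non-zero linear forms over a field $k'\supset k$ with $[k':k]\le2$. Since $\mathfrak a$ is not principal, $\delta$ is not a fifth power in $k$, nor in $k'$. So the five vectors are conjugate over $k'$. One of the linear forms vanishes at one of them, and hence at all of them. This is impossible. Q.E.D.

## §2 Rational points on quadric surfaces

In this section $\Lambda$ is a Euclidean lattice of rank four with norm $\|\ \|$. We are given an integer valued symmetric bilinear form $F$ on $\Lambda$ such that $|F(x,y)|\le\|x\|\|y\|$, and a number $T\geq2$. A *zero* is a vector $x\in\Lambda\setminus\{0\}$ with $F(x,x)=0$ and $\|x\|\le T$. Zeros are always counted up to scalars.

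If $\det F\ne0$, we write $\det F=df^2$ with $d$ square-free and $f>0$. Otherwise we put $d=0$.

**Lemma (2.1)** *Let $x_1,\dots,x_n$ be pairwise non-proportional isotropic vectors of a non-degenerate real ternary form $F$. Suppose $F(x_i,x_j)\in m\mathbb Z$ and $|F(x_i,x_j)|\le\Phi$ for all $i,j$. Then $n\ll1+(\Phi/m)^{1/2}$.*

*Proof.* Let $n\ge2$. Identify the space with $\mathrm{Sym}^2\mathbb R^2$ so that $x_i=\pm u_i^2$ and $|F(x_i,x_j)|=\langle u_i,u_j\rangle^2$. We may assume that $|\langle u_1,u_2\rangle|$ is maximal. Then the coordinates of each $u_i$ in the basis $u_1,u_2$ lie in $[-1,1]$. Two of the coordinate vectors span lines at an angle at most $\pi/n$. For this pair, $m\le\langle u_i,u_j\rangle^2\le(2\pi/n)^2\Phi$. Q.E.D.

**Lemma (2.2)** *Suppose all eigenvalues of $F$ with respect to $\|\ \|$ are $\pm1$. Let $\Pi\subset\Lambda$ be a primitive sublattice of rank three on which $F$ is non-degenerate. The number of zeros in $\Pi$ is*

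$$\ll T^\epsilon\big(1+fT/\operatorname{cov}(\Pi)\big).$$

*Proof.* We may assume there are three zeros. They are independent, so $\operatorname{cov}(\Pi)\le T^3$. Put $n=|\det F|_\Pi|$, so that $1\le n\le\operatorname{cov}(\Pi)^2$. We shall divide the zeros into $O(T^\epsilon)$ classes. Within each class, the values $F(x,y)$ will be $O(nT^2/\operatorname{cov}(\Pi)^2)$ and will be divisible by a fixed integer $m\gg n/f^2$. Lemma (2.1) then gives the result.

First consider the real place. The span of $\Pi$ meets the two eigenspaces of $F$ in total dimension at least two. So in suitable orthonormal coordinates

$$F(x,x)=\pm x_1^2\pm x_2^2+a_3x_3^2,\qquad |a_3|=n/\operatorname{cov}(\Pi)^2\in[T^{-6},1].$$

Write $\pm x_1^2\pm x_2^2=l(x)l'(x)$ with complex linear forms. For a zero, $l(x),l'(x)\ll T$ and $|l(x)l'(x)|\le|a_3|T^2$. Put the zeros with $|l(x)|\le|a_3|T$ in one class, and classify the others by the dyadic size of $|l(x)|$. There are $O(\log T)$ classes. In each of them $l(x)l'(y)\ll|a_3|T^2$, and so $F(x,y)\ll|a_3|T^2$.

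Now let $p\mid n$ be odd. Over $\mathbb Z_p$ write $F(x,x)=\sum a_ix_i^2$ on $\Pi$, where the $a_i$ have valuations $e_1\le e_2\le e_3$. Restriction of dual lattices $\Lambda^*\to\Pi^*$ is surjective. So the image of $\Lambda/\Pi\cong\mathbb Z$ is a cyclic subgroup of $\Pi^*/\Pi$ whose index divides $\det F$. Therefore $e_1+e_2\le\operatorname{ord}_p(df^2)$.

Put $e=e_3$ if $e_1+e_2$ is even, and $e=e_3+1$ otherwise. Then $e\ge\operatorname{ord}_p(n/f^2)$. We claim that there is an index $i$ such that $p^e\mid a_ix_i^2$ for all zeros. In the even case take $i=3$. In the odd case, $a_1x_1^2$ and $a_2x_2^2$ have valuations of different parity, so both are divisible by $p^{e_3}$. We take the index $i\in\{1,2\}$ with $e_i\not\equiv e_3\pmod2$.

Write the sum of the other two terms as $l(x)l'(x)$, with integral linear forms over an extension of $\mathbb Q_p$ of degree at most four. This product is divisible by $p^e$ at every zero. Classify the zeros by $\min(\operatorname{ord}_pl(x),e)$. There are $O(e+1)$ classes. In each of them $p^e$ divides $l(x)l'(y)$ and $a_ix_iy_i$, and hence divides $F(x,y)$.

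For $p=2$, pass to a sublattice of bounded index with an orthogonal basis, multiply the zeros by a bounded power of $2$, and argue in the same way with $e=e_3$. Only a bounded power of $2$ is lost.

The common refinement of these partitions has $O(n^\epsilon\log T)$ classes. Q.E.D.

**Proposition (2.3)** *Suppose $F$ has rank at least three.*

(1) *If $d\ne0,1$, the number of zeros is $\ll T^\epsilon(T+T^2|d|^{-1/2})$.*

(2) *If $d=0$ or $1$, the zeros, with at most one exception, lie in $O(T)$ totally isotropic sublattices of rank two.*

*Proof.* If $d\ne0$, we diagonalize $F$ in an orthonormal basis and decrease the norm until all eigenvalues are $\pm1$. This only adds zeros. Now $\operatorname{cov}(\Lambda)=f|d|^{1/2}$.

(1) If $F$ is degenerate on a primitive sublattice $\Pi$ of rank three, then $\Pi$ modulo its radical is anisotropic, because $d\neq1$. So $\Pi$ contains at most one zero. By this remark and Lemma (2.1), there are $O(T)$ zeros if they all lie in one hyperplane. We may therefore assume that the successive minima $m_1\le\dots\le m_4$ of $\Lambda$ are at most $T$.

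Choose a basis in which $\|x\|\asymp\max|x_i|m_i$, and put $T_i=T/m_i\ge1$. For $c\in\mathbb Z^4\setminus\{0\}$ put $H(c)=\max|c_i|T_i$. If $c$ is primitive, the lattice $\Pi_c=\{x\mid c\cdot x=0\}$ has covolume $\asymp\operatorname{cov}(\Lambda)H(c)/T$.

Let $n(Z)=\prod_i\max(1,Z/T_i)$. For $Z\ge T_4$ the function $n(Z)/Z$ is continuous, non-decreasing and unbounded, and its initial value is at most $1$. Choose $Z_0\geq T_4$ with $n(Z_0)=CZ_0$, where $C$ is a large absolute constant. Then

$$Z_0^3\le CT_1T_2T_3T_4\ll T^4|d|^{-1/2}.$$

There are at least $CZ_0$ vectors $c$ with $0\le c_i\le Z_0/T_i$. For a given zero $x$, the integer $c\cdot x$ takes $O(Z_0)$ values on them. Hence $x\in\Pi_c$ for a primitive $c$ with $H(c)\le Z_0$.

For $T_4\le Z\le Z_0$, there are $O(n(Z))=O(Z)$ vectors with $H(c)\le Z$, and there are none for $Z<T_4$. So $\sum1/H(c)\ll\log T$. By Lemma (2.2), the number of zeros is

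$$\ll T^\epsilon\sum_{H(c)\le Z_0}\Big(1+\frac{fT^2}{\operatorname{cov}(\Lambda)H(c)}\Big)\ll T^\epsilon\big(T^{4/3}|d|^{-1/6}+T^2|d|^{-1/2}\big).$$

Finally, $T^{4/3}|d|^{-1/6}\le T+T^2|d|^{-1/2}$.

(2) If $d=0$, apply Lemma (2.1) with $m=1$ and $\Phi=T^2$ to $\Lambda$ modulo its radical. The possible exception is the radical itself.

If $d=1$ and a zero exists, $F$ is hyperbolic over $\mathbb Q$. So $\Lambda$ lies in a maximal lattice on which $F(x,x)$ is integral, and this lattice is isometric to $(\mathrm M_2(\mathbb Z),\det)$. Since the eigenvalues are $\pm1$, the norm is $2^{-1/2}|g_1x\,{}^tg_2|$ for some $g_1,g_2\in\mathrm{SL}(2)_{\mathbb R}$. A zero is a multiple of $u\,{}^tv$, with $u,v\in\mathbb Z^2$ primitive and $|g_1u||g_2v|\ll T$. One of the two factors is $O(T^{1/2})$. A plane lattice of covolume one has $O(T)$ primitive vectors of that length, and fixing $u$ or $v$ defines a totally isotropic plane. Q.E.D.

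## §3 The cusp and the sum over isotropic vectors

Let $X$ be large and put $Y=X^{1/4}$. For $g\in G_{\mathbb R}$, let $t_i(g)^{-1}$ be the length of a shortest non-zero vector of $g_i\mathbb Z^2$, and put $t(g)=\max(t_1(g),t_2(g))$. We first dispose of the classes which lie far in the cusp.

**Lemma (3.1)** *There are $O(X^{1+\epsilon})$ pairs $(D,\mathfrak c)$ with $X/2<|D|\le X$ and $t(g_x)>Y^{1/7}$.*

*Proof.* For $i=1$ or $2$, there is $n\in\mathbb Z^2\setminus\{0\}$ with $|\gamma_i^{-1}n|\ll Y^{-1/7}$. Let $\alpha\in\mathfrak a^i$ be $\langle\xi,n\rangle$ or $\langle\eta,n\rangle$ accordingly. By (1.6), both $\alpha/\theta^i$ and $\alpha^\sigma/\theta_*^i$ are $O(Y^{6/7})$. So $\nu=\alpha^5/\delta^i\in\mathcal O_k$ satisfies

$$|\nu|,|\nu^\sigma|\ll X^{15/14},\qquad \nu\nu^\sigma=z^5,\qquad z\in\mathbb Z,\quad 0<|z|\ll X^{3/7}.$$

If $\nu$ were rational, then $\nu=(\nu/z^2)^5$, and $\mathfrak a$ would be principal. So $\nu$ is irrational. Since $(\nu)=(\alpha\mathfrak a^{-i})^5$, the pair $(\nu,i)$ determines $(D,\mathfrak c)$.

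Write $\nu=e(j+m\sqrt D)/2$, where $e$ is the largest rational integer dividing $\nu$ in $\mathcal O_k$. Then

$$j^2-Dm^2=4z^5/e^2,\qquad e^2\mid z^5,\qquad\gcd(j,m)\le2,\qquad1\le|m|\ll X^{4/7}.$$

Given $z$, there are $O(X^\epsilon)$ choices of $e$. Given also $m$, the integer $j$ lies in $O(X^\epsilon)$ residue classes modulo $m^2$. As $|D|\le X$, it also lies in two intervals of length $O(X^{1/2}|m|)$. The integers $z,e,m,j$ determine $D$ and $\nu$. So the total is

$$\ll X^{3/7+\epsilon}\sum_{1\le m\ll X^{4/7}}(1+X^{1/2}/m)\ll X^{1+\epsilon}.$$

Q.E.D.

We call an isotropic $w\in W_{\mathbb Z}$ *generic* if $ab$ is not a square, where $0$ counts as a square. In this case $a$, $b$, $\mu=b-a$ and $R=\tau^2-4ab\mu^2$ are all non-zero.

Put $C=MB\overline M$. Then $C^2=\mu^2b$ and $AC+CA=\tau$. So $1,A,C,AC$ span a ring $\mathcal O$ whose multiplication table depends only on $a,b,\tau$. The trace form has determinant $\pm R^2$ in this basis, so $\mathcal O$ has index $|R|$ in $\mathrm M_2(\mathbb Z)$.

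**Lemma (3.2)** *The generic vectors with given $a,b,\tau$ form $O(|\mu R|^\epsilon s(a)s(b))$ orbits under $G_{\mathbb Z}$.*

*Proof.* Let $Z$ be a traceless endomorphism of a lattice of rank two, with $Z^2=z\neq0$. The $Z$-stable sublattices with cyclic quotient of order $n$ correspond to the zeros in $\mathbb P^1(\mathbb Z/n)$ of the form $\langle Zu,u\rangle$, which has discriminant $4z$. Removing the content and completing the square, we find $O(p^{\operatorname{ord}_ps(z)})$ zeros modulo any power of $p$. So there are $O(n^\epsilon s(z))$ such sublattices.

Fix a generic $w$, and let $w'=(A',B',M')$ have the same invariants. By the Skolem–Noether theorem, $A'=P^{-1}AP$ and $C'=P^{-1}CP$ for some $P\in\mathrm{GL}(2)_{\mathbb Q}$. Put $L_1=P\mathbb Z^2$ and $L_2=PM'\mathbb Z^2$. Since

$$w'=\big(P^{-1}AP,\ (PM')^{-1}(C/\mu)(PM'),\ P^{-1}(PM')\big),$$

the pair $(L_1,L_2)$ determines $w'$ up to $\mathrm{GL}(2)_{\mathbb Z}^2$. This accounts for at most four $G_{\mathbb Z}$-orbits.

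Scale $P$ so that $L_1\subset\mathbb Z^2$ with cyclic quotient. The lattice $L_1$ is stable under $\mathcal O\supset R\,\mathrm M_2(\mathbb Z)$, so its index divides $R$. Taking $Z=A$, we get $O(|R|^\epsilon s(a))$ choices for $L_1$.

The lattice $L_2$ has index $|\mu|$ in $L_1$ and is stable under $C/\mu$, whose square is $b$. Fix one such lattice $L_2^0$. For any other, $\mu L_2$ has index $\mu^2$ in $L_2^0$. So $L_2$ is homothetic to a stable sublattice of $L_2^0$ with cyclic quotient of order dividing $\mu^2$, and it is determined by that sublattice. This leaves $O(|\mu|^\epsilon s(b))$ choices. Q.E.D.

We fix a Haar measure $dg$ on $G_{\mathbb R}$.

**Lemma (3.3)** *If $w$ is generic and $1\le r\le Y$, the set of $g\in G_{\mathbb R}$ with $|gw|\le r$ has volume $O(Y^\epsilon r^2|ab|^{-1/2})$.*

*Proof.* Replacing $w$ by a real translate, we may assume $|w|\le r$. The matrices $1,A,C,AC$ form a basis with determinant $\pm R$, and $|R|\ge1$. If $|gw|\le r$, these matrices and their conjugates by $g_1$ have size $Y^{O(1)}$. Hence $|g_1|\le Y^{O(1)}$. Since $|\mu|\geq1$ and $|g_1Mg_2^{-1}|\le r$, also $|g_2|\le Y^{O(1)}$.

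It is now enough to show that the conditions $|g_1|\le Y^{O(1)}$ and $|g_1Ag_1^{-1}|\le r$ define a set of volume $O(r|a|^{-1/2}\log Y)$, since the same will hold for $g_2$ and $B$. After conjugating by an element of size $Y^{O(1)}$, we may assume that $A$ is diagonal or skew-symmetric.

In the diagonal case write $g_1=k\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)\operatorname{diag}(t,t^{-1})$ with $k\in\mathrm{SO}(2)$. The measure is $dk\,du\,d^\times t$, and the conditions give $u\ll r|a|^{-1/2}$ and $|\log t|\ll\log Y$.

In the skew-symmetric case write $g_1=k\operatorname{diag}(t,t^{-1})k'$ with $t\ge1$. The measure is $\ll t^2dk\,d^\times t\,dk'$, and $t^2\ll r|a|^{-1/2}$. Q.E.D.

Let $\mathfrak F\subset G_{\mathbb R}/G_{\mathbb Z}$ be the set where $t(g)\le2Y^{1/7}$. Let $d(w)$ be the square-free part of $\Delta(w)$, with $d(w)=0$ if $\Delta(w)=0$. Define

$$\omega(w)=\max(1,|d(w)|)^{-1/2},\qquad I(r)=\int_{\mathfrak F}\ \sum_{w\in\mathscr W,\ |gw|\le r}\omega(w)\,dg.$$

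**Proposition (3.4)** (1) *If $g\in\mathfrak F$ and $w\in\mathscr W$, then $|gw|\gg Y^{-2/21}$.*

(2) *If $0<r\ll Y^{2/5}$, then $I(r)\ll Y^{1+\epsilon}r^{7/2}$.*

*Proof.* Write $t_i=t_i(g)$ and $t=t(g)$. By reduction theory, $t_i\gg1$, and $g_i$ is represented by $\operatorname{diag}(t_i^{-1},t_i)$ multiplied on the left by a bounded element. A dyadic range of $(t_1,t_2)$ has measure $O(t_1^{-2}t_2^{-2})$.

(1) The adjugate of the Gram matrix of $\phi_w$ is a non-zero integral matrix. So the corresponding adjugate for $gw$ has size $\gg t^{-2}$. It is also $O(|gw|^3)$. Hence $|gw|\gg t^{-2/3}\gg Y^{-2/21}$.

(2) We prove that for $r\ge1$,

$$I(r)\ll Y^\epsilon(r^6+r^5Y^{2/7}).\tag{3.5}$$

This suffices. For $1\le r\ll Y^{2/5}$, both terms in the bracket are $O(Yr^{7/2})$. For $Y^{-2/21}\ll r<1$, we have $I(r)\le I(1)\ll Y^{2/7+\epsilon}$, while $Yr^{7/2}\gg Y^{2/3}$.

Consider first the generic vectors. We have $a,b\ll r^2$ and $\Delta\ll r^4$. By (1.3), the values $a,b,\Delta$ determine $\tau$. Unfolding the integral and applying Lemmas (3.2) and (3.3), the contribution is

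$$\ll Y^\epsilon r^2\Big(\sum_{0<|a|\ll r^2}\frac{s(a)}{|a|^{1/2}}\Big)^2\Big(1+\sum_{0<|\Delta|\ll r^4}\frac{s(\Delta)}{|\Delta|^{1/2}}\Big)\ll Y^\epsilon r^6.$$

Here we used $\sum_{n\le N}s(n)n^{-1/2}\ll N^{1/2}\log2N$.

For the other vectors we use $\omega(w)\le1$ and fix $g$. Then

$$A_{11},A_{21}\ll r,\qquad A_{12}\ll rt_1^2,$$

and similarly for $B$ with $t_2$. Also

$$M_{11}\ll rt_1/t_2,\qquad M_{22}\ll rt_2/t_1,\qquad M_{12}\ll rt_1t_2,\qquad M_{21}\ll r.$$

Given $a=A_{11}^2+A_{12}A_{21}$, choose $A_{11}$ and apply the divisor bound unless $A_{11}^2=a$. This gives $O(Y^\epsilon r)$ matrices $A$ if $a$ is not a square, and $O(Y^\epsilon rt_1^2)$ in any case. The same holds for $B$.

Given $\mu$, there are $O(r^2+rt)$ pairs $(M_{11},M_{22})$. The divisor bound applies to $(M_{12},M_{21})$ unless $M_{11}M_{22}=\mu$. In that case there are $O(rt_1t_2)$ pairs $(M_{12},M_{21})$. The number of pairs $(M_{11},M_{22})$ with product $\mu$ is $O(Y^\epsilon)$ if $\mu\neq0$, and $O(r\max(t_1/t_2,t_2/t_1))$ if $\mu=0$. So the number of matrices $M$ is $O(Y^\epsilon(r^2+rt^2))$ if $\mu\ne0$, and $O(Y^\epsilon r^2t^2)$ if $\mu=0$.

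There are $O(Y^\epsilon r^2)$ pairs $(a,b)$ with $ab$ a square. Up to a factor $Y^\epsilon$, the numbers of vectors in the three possible cases are as follows.

- If $a\ne b$, there are $\ll r^2\cdot rt_1^2\cdot rt_2^2\cdot(r^2+rt^2)$.
- If $a=b$ is not a square, there are $\ll r^2\cdot r\cdot r\cdot r^2t^2$.
- If $a=b$ is a square, there are $\ll r\cdot rt_1^2\cdot rt_2^2\cdot r^2t^2$.

Each of these is $O(t_1^2t_2^2(r^6+r^5Y^{2/7}))$. Integrating over the $O(\log^2Y)$ dyadic ranges of $(t_1,t_2)$ gives (3.5). Q.E.D.

## §4 The first moment of the 5-torsion

We can now prove the result stated in the introduction.

**Theorem (4.1)** *For every $\epsilon>0$,*

$$\sum_{|D|\le X}h_5(D)\ll_\epsilon X^{1+\epsilon},$$

*where the sum is over the discriminants of all real and imaginary quadratic fields.*

*Proof.* The trivial classes contribute $O(X)$. By a dyadic decomposition and Lemma (3.1), it is enough to count the pairs $(D,\mathfrak c)$ with $\mathfrak c$ of order five, $X/2<|D|\le X$ and $t(g_x)\le Y^{1/7}$. Let $\mathscr X$ be the union of the $G_{\mathbb Z}$-orbits of the points attached to these pairs.

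Let $\Omega$ be a small fixed neighborhood of $1$ in $G_{\mathbb R}$. For $g\in\Omega g_x$ we have $t(g)\le2Y^{1/7}$ and $|gx|\le C_1Y$, with an absolute constant $C_1$. By unfolding and Proposition (1.7)(2), the number of pairs is

$$\ll\int_{\mathfrak F}\#\{x\in\mathscr X\mid|gx|\le C_1Y\}\,dg.\tag{4.2}$$

Fix $g$, and measure lengths and covolumes after applying $g$. For each $x$ counted in (4.2), choose a shortest non-zero vector $w$ of $U(x)\cap W_{\mathbb Z}$. It is primitive, and it lies in $\mathscr W$ by Proposition (1.7)(3). Let $r$ be the power of $2$ with $r/2<|gw|\le r$.

By Proposition (1.2)(3), $\beta_5(x,x)$ spans $\wedge^5U(x)$. It has bounded denominator, so

$$\operatorname{cov}(U(x)\cap W_{\mathbb Z})\ll|\beta_5(gx,gx)|\ll Y^2.$$

Minkowski's theorem and Proposition (3.4)(1) now give

$$Y^{-2/21}\ll r\ll Y^{2/5}.\tag{4.3}$$

Since $x$ is pure, it is an isotropic vector of $F_w$ in $\Lambda_w$. The minimality of $w$ keeps $x$ away from small lines on this quadric surface.

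**Lemma (4.4)** *If $\Gamma\subset\Lambda_w$ is a totally isotropic sublattice of rank two containing $x$, then $\operatorname{cov}(\Gamma)\gg r^3$.*

*Proof.* Let $y,y'$ be a reduced basis of $\Gamma$. The map $\beta_1$ vanishes on $\Gamma\times\Gamma$. By Proposition (1.2), $y$ and $y'$ are pure, and $U'=U(y)\cap U(y')$ has dimension three. As $x$ is a combination of $y$ and $y'$, we have $U'\subset U(x)$. So every non-zero vector of $U'\cap W_{\mathbb Z}$ has length greater than $r/2$. Therefore

$$r^3\ll\operatorname{cov}(U'\cap W_{\mathbb Z})\ll|\beta_3(gy,gy')|\ll|gy||gy'|\ll\operatorname{cov}(\Gamma).$$

Q.E.D.

We now count the points $x$ which give a fixed $w$. For $y,y'\in\Lambda_w$,

$$|F_w(y,y')|\,|gw|=|\beta_1(gy,gy')|\ll|gy||gy'|.$$

So §2 applies to $F=2F_w$ with the norm $\|y\|=C_2r^{-1/2}|gy|$, where $C_2$ is an absolute constant. Our points are primitive zeros for some $T\asymp Yr^{-1/2}$. By (4.3), we have $T\gg r^2$ and $2\le T\le Y^{O(1)}$. By Proposition (1.4), $F$ has rank at least three, and its invariant $d$ is $d(w)$.

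Suppose $d\ne0,1$. Then $|d|^{1/2}\le|\Delta(w)|^{1/2}\ll r^2\ll T$. So Proposition (2.3)(1) gives

$$O(Y^\epsilon T^2|d|^{-1/2})=O(Y^\epsilon T^3r^{-2}|d|^{-1/2})$$

points.

Suppose $d=0$ or $1$. By Proposition (2.3)(2), all but $O(1)$ of our points lie in $O(T)$ totally isotropic lattices of rank two. By Lemma (4.4), any of these lattices which contains one of our points has covolume $\gg r^2$ for $\|\ \|$. It therefore contains $O(1+T^2r^{-2})$ primitive vectors of norm at most $T$. This gives $O(T^3r^{-2})$ points.

In both cases, the number of points $x$ belonging to $w$ is

$$\ll Y^\epsilon T^3r^{-2}\omega(w)\ll Y^{3+\epsilon}r^{-7/2}\omega(w).$$

There are $O(\log Y)$ values of $r$. By Proposition (3.4)(2), the integral (4.2) is

$$\ll Y^{3+\epsilon}\sum_rr^{-7/2}I(r)\ll Y^{4+\epsilon}\ll X^{1+\epsilon}.$$

Q.E.D.

Let $D_5$ be the dihedral group of order ten. Let $N_5(X)$ and $N_{10}(X)$ be the numbers of fields of degree five and ten whose Galois closure has group $D_5$ and whose absolute discriminant is at most $X$.

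**Corollary (4.5)** (1) *For fixed $0<\lambda<1$, the number of $|D|\le X$ with $h_5(D)>|D|^\lambda$ is $O(X^{1-\lambda+\epsilon})$, where the constant may also depend on $\lambda$.*

(2) *For large $X$,*

$$X^{1/2}\ll N_5(X)\ll X^{1/2+\epsilon},\qquad X^{1/5}\ll N_{10}(X)\ll X^{1/5+\epsilon}.$$

*Proof.* Statement (1) follows from Theorem (4.1) on dyadic ranges.

The lower bounds in (2) are due to Klüners [12], and so is the reduction of the upper bounds to the first moment of $h_5$. We recall this reduction. Let $L$ be a $D_5$-extension of $\mathbb Q$ with quadratic subfield $k=\mathbb Q(\sqrt D)$, and let $n$ be the norm of the conductor of $L/k$. The quintic subfields have absolute discriminant $(|D|n)^2$, and $L$ has absolute discriminant $|D|^5n^4$.

The conductor is Galois invariant, and $D_5$ cannot be the inertia group at a prime other than $5$. So $n$ is a square or five times a square. By class field theory, there are $O(n^\epsilon h_5(D))$ fields $L$ for given $D$ and $n$. We apply Theorem (4.1) to the ranges $|D|\le X^{1/2}/n$ and $|D|\le X^{1/5}n^{-4/5}$, and sum over $n$. Q.E.D.

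**Remark (4.6)** Since $h_5(D)\ge1$, the Dirichlet series $\sum_Dh_5(D)|D|^{-s}$ has abscissa of convergence exactly $1$. We have not shown that the mean value of $h_5(D)$ is bounded, and the constants of [5] remain conjectural. For $r\asymp Y^{2/5}$ and a typical $w$, the two terms in Proposition (2.3)(1) have the same size. An asymptotic formula by this method would therefore need cancellation in the sum over $w$.

## References

[1] M. Bhargava, *Higher composition laws I*, Ann. of Math. **159** (2004), 217–250.

[2] T. D. Browning and D. R. Heath-Brown, *Counting rational points on quadric surfaces*, Discrete Analysis 2018:15.

[3] S. Chan and P. Koymans, *A new pointwise bound for 3-torsion of class groups*, arXiv:2505.00611.

[4] C. Chevalley, *The algebraic theory of spinors*, Columbia University Press, 1954.

[5] H. Cohen and H. W. Lenstra, Jr., *Heuristics on class groups of number fields*, Lecture Notes in Math. **1068**, Springer, 1984, 33–62.

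[6] H. Davenport and H. Heilbronn, *On the density of discriminants of cubic fields II*, Proc. Roy. Soc. London A **322** (1971), 405–420.

[7] M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, *The distribution of closed geodesics on the modular surface, and Duke's theorem*, Enseign. Math. **58** (2012), 249–313.

[8] J. S. Ellenberg, *Recent progress around Cohen–Lenstra heuristics*, arXiv:2606.06024.

[9] C. Frei, E. Sofos and M. Widmer, *Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields*, arXiv:2610.18491.

[10] C. Frei and M. Widmer, *Averages and higher moments for the ℓ-torsion in class groups*, arXiv:1810.04732.

[11] D. R. Heath-Brown and L. B. Pierce, *Averages and moments associated to class numbers of imaginary quadratic fields*, Compositio Math. **153** (2017), 2287–2309.

[12] J. Klüners, *Asymptotics of number fields and the Cohen–Lenstra heuristics*, J. Théor. Nombres Bordeaux **18** (2006), 607–615.

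[13] P. Koymans and J. Thorner, *Bounds for moments of ℓ-torsion in class groups*, arXiv:2309.07204.

[14] A. Kuznetsov, *On linear sections of the spinor tenfold, I*, arXiv:1801.00037.

[15] Y. Liu and L. Manivel, *On linear sections of the spinor tenfold II*, arXiv:2504.21056.

[16] G. Malle, *On the distribution of Galois groups*, J. Number Theory **92** (2002), 315–329.

[17] D. J. Wright and A. Yukie, *Prehomogeneous vector spaces and field extensions*, Invent. Math. **110** (1992), 283–314.

[18] A. Yukie, *On the Shintani zeta function for the space of binary tri-Hermitian forms*, arXiv preprint, 1995.
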